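# Fused flags, Yangians, and Catanese's conjecture for Hermitian symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Catanese conjectured that every rational homogeneous variety has a full strong exceptional collection whose morphisms reproduce the Bruhat order. We prove this for all compact Hermitian symmetric spaces, with a collection of equivariant vector bundles. For the Freudenthal variety $E_7/P_7$, no full exceptional collection of vector bundles appears to have been known.

The bundles are simple modules over a shifted Yangian. Their $q$-characters are coordinates of a fused flag in the sense of Ekhammar, Shu and Volin. We show that the Yangian acts on the Ext groups between these bundles, and we deduce the required vanishing from a bound on spectral parameters.

## 1 Introduction

A full exceptional collection serves as a basis of the derived category $D^b(X)$ of a smooth projective variety. A sequence of objects is *exceptional* if $\mathrm{Ext}^\bullet(E,E)=\mathbb C$ for each member and $\mathrm{Ext}^\bullet(E',E)=0$ whenever $E'$ comes after $E$. It is *full* if it generates $D^b(X)$, and *strong* if $\mathrm{Ext}^{>0}$ vanishes between all members.

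For $X=G/P$ such a collection has as many members as there are Schubert varieties. Catanese's conjecture [Bö, Conjecture 2.2.1] asks for a full strong exceptional collection indexed by the Schubert varieties, with morphisms respecting the Bruhat order. In its sharpest form, stated for maximal $P$, a nonzero morphism exists exactly when one Schubert variety contains the other. A companion conjecture [KP, Conjecture 1.1] asks for a full exceptional collection of vector bundles.

We prove both conjectures for Hermitian symmetric spaces. The method comes from quantum integrability.

### 1.1 Concept: Baxter's relation as an exact sequence

The Yangian of $\mathfrak{sl}_2$ has two-dimensional modules with $q$-characters $T_k$, where $k$ is a spectral parameter. A subalgebra, the shifted Yangian, has one-dimensional modules with $q$-characters $\Psi_k$. They satisfy Baxter's relation
$$T_1\Psi_0=\Psi_2+\Psi_{-2}.$$
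The shifted Yangian contains the Borel subalgebra, so its modules give equivariant bundles on $\mathbb P^1$. The module $\Psi_{2s}$ gives $\mathcal O(-s)$, and Baxter's relation becomes the Euler sequence
$$0\to\mathcal O(-1)\to\mathbb C^2\otimes\mathcal O\to\mathcal O(1)\to0 .$$

The Euler sequence lets us slide the pair $(\mathcal O(-1),\mathcal O)$ along the spectral axis in either direction. If the Ext groups are themselves Yangian modules, sliding one way bounds their spectral parameters from above, and sliding the other way bounds them from below. The two bounds leave room only for the morphisms of an exceptional collection. We carry out this argument in arbitrary rank.

### 1.2 State of the art

**Exceptional collections.** The irreducible compact Hermitian symmetric spaces are the Grassmannians, quadrics, Lagrangian Grassmannians, spinor varieties, the Cayley plane and the Freudenthal variety. Catanese's conjecture for the first two families follows from Kapranov's work [Ka].

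Kuznetsov and Polishchuk [KP] built exceptional collections of the expected length for classical groups. Fonarev [Fo] proved their fullness on Lagrangian Grassmannians, using exact complexes that are close relatives of the sequences below. Faenzi and Manivel [FaM] found a full strong collection on the Cayley plane. Benedetti, Faenzi and Smirnov [BFS] treated the spinor 15-fold and proposed a collection for the Freudenthal variety. Samokhin and van der Kallen [SK] constructed full exceptional collections on every $G/P$. Their objects are complexes, and their theorem does not give strongness.

**Q-systems.** Ekhammar, Shu and Volin [ESV] assemble Baxter's Q-functions into vectors, one in each fundamental representation. These vectors are the Plücker coordinates of a family of complete flags, called a fused flag, and the transfer matrices are bilinear in them.

Francone and Leclerc [FL] study the space of framed versions of such flags, which they call bands. In simply-laced types they identify its invariant functions with Grothendieck rings of quantum affine and shifted quantum affine algebras; see [KLLPW] for Yangians. Section 2 adapts their arguments. The windows and the root-lattice grading that we use go back to [HL] and [KKOP].

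### 1.3 The goal, results, and structure of the paper

**Theorem 1.1.** *Let $X=G/P$ be a compact Hermitian symmetric space, with $G$ semisimple and simply connected. There are $G$-equivariant vector bundles $E_Z$, indexed by the Schubert varieties $Z\subseteq X$, which generate $D^b(X)$ and satisfy*
$$\mathrm{End}(E_Z)=\mathbb C,\qquad \mathrm{Ext}^{>0}(E_Z,E_{Z'})=0,\qquad \mathrm{Hom}(E_Z,E_{Z'})\neq0\iff Z'\subseteq Z .$$

The proof has three parts. First, the coordinates of a fused flag are $q$-characters of simple modules, and these modules are linked by short exact sequences. Second, the Yangian acts on the Ext groups between the associated bundles. Third, the spectral parameters of this action lie in an explicit interval. The conjectures for other $G/P$ are not settled here.

Section 2 concerns fused flags. Section 3 constructs the bundles and works out $\mathrm{Gr}(2,4)$. Section 4 proves Theorem 1.1, and Section 5 gives two applications.

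## 2 Fused flags and Q-functions

Until the end of Section 4, $G$ is simply connected of type $A$, $D$, $E$ or $C_n$, with Lie algebra $\mathfrak g$. We fix a cominuscule node $o$, so $o=n$ in type $C_n$. Let $P\supset B$ be its maximal parabolic subgroup, $X=G/P$ and $N=\dim X$. The symmetrised Cartan matrix is $(c_{ab})$, with $c_{aa}=2d_a$. Here $d_a=1$, except that $d_n=2$ in type $C_n$. Put $d=d_o$.

The fused flags live in a simply-laced group $\mathsf G$.

- In types $A,D,E$, we take $\mathsf G=G$ and let $\kappa$ be the Coxeter number.
- In type $C_n$, we take $\mathsf G=\mathrm{Spin}(2n+2)$, with nodes $1,\dots,n-1,n,n'$, and put $d_{n'}=2$ and $\kappa=2n+2$.

Roots, simple reflections $s_a$, fundamental weights $\omega_a$ and the form $(\cdot,\cdot)$ with $(\alpha,\alpha)=2$ refer to $\mathsf G$. Let $\Phi^+$ be the set of positive roots, $\ell=|\Phi^+|$, and $U,U_-$ the maximal unipotent subgroups. Let $v_a\in V(\omega_a)$ be a highest vector and $v_a^*$ the dual weight covector.

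The representation $V(\omega_o)$ is minuscule. Let $\Omega$ be its set of weights and $(e_\gamma)$ a weight basis. The dominance order on $\Omega$ is generated by the steps $\gamma\to\gamma+\alpha_a$, and it is isomorphic to the inclusion order on Schubert varieties of $X$ [Pr]. In type $C_n$ both posets consist of the strict partitions with parts at most $n$. The poset has $N+1$ ranks, and each $\gamma\in\Omega$ has $(\gamma,\beta)=1$ for exactly $N$ roots $\beta$.

### 2.1 The periodic word

Split the nodes of $\mathfrak g$ into even and odd ones, with neighbours of opposite parity and $o$ of the parity of $d$. The *layer* at time $k\in\mathbb Z$ is the set of nodes of the parity of $k$. In type $C_n$, the node $n$ is recorded as $n$ when $k\equiv2$ and as $n'$ when $k\equiv0 \pmod 4$.

Listing the layers in order gives a word $(i_j)_{j\in\mathbb Z}$. We write $k_j$ for the time of the $j$-th letter and let $j=0$ end a layer. Let $p$ be the number of letters in $2d$ consecutive layers. Put
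$$w_0=1,\qquad w_j=w_{j-1}s_{i_j},\qquad \beta_j=w_j\alpha_{i_j}.$$

Any $\kappa$ consecutive layers form a reduced word for the longest element. In types $A,D,E$ this is the classical property of bipartite Coxeter elements [St]. In type $C_n$, take the bipartite reduced word for the longest element of $B_{n+1}$ and move all copies of the short reflection to the right. This leaves our word. Its $n(n+1)=\ell$ reflections are distinct, so it is reduced. It is a word of the kind studied in [FO].

Consequently the roots in layer $k+\kappa$ are the negatives of those in layer $k$. We order the letters within the layers so that, for all $j$,
$$\beta_{j+\ell}=-\beta_j,\qquad \{\beta_{j-\ell+1},\dots,\beta_j\}=w_j\Phi^+. \tag{2.1}$$

### 2.2 Fused flags and windows

Let $x_a(t)$ be the simple root subgroups and $\bar s_a$ the lifts corresponding to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $\bar w_0=1$ and $\bar w_j=\bar w_{j-1}\bar s_{i_j}$. Then $u_j(t)=\bar w_{j-1}x_{i_j}(t)\bar w_{j-1}^{-1}$ is the root subgroup of $-\beta_j$.

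A *framed fused flag* is a sequence $F_j\in\mathsf G$ with
$$F_j=F_{j-1}\,u_j(t_j),\qquad t_j\in\mathbb C. \tag{2.2}$$
Any one $F_j$ and all the $t_l$ can be chosen freely. A regular function means a polynomial in these data. Define the Q-vectors, their top components, and the coordinates of the frame by
$$Q_a(j)=F_j\bar w_jv_a,\qquad \Psi_a(j)=\langle v_a^*,Q_a(j)\rangle,\qquad \Delta_\gamma(j)=\langle v_o^*,F_je_\gamma\rangle .$$
For each $j$ the $Q_a(j)$ are the Plücker coordinates of a complete flag, and $Q_a(j)=Q_a(j-1)$ unless $i_j=a$. Equations (2.1) and (2.2) give
$$Q_a(l)=F_j\bar w_lv_a\qquad (j-\ell\le l\le j), \tag{2.3}$$
$$\Delta_\gamma(j)=\begin{cases}\Delta_\gamma(j-1)+c\,t_j\,\Delta_{\gamma-\beta_j}(j-1),&(\gamma,\beta_j)=1,\\ \Delta_\gamma(j-1),&\text{otherwise,}\end{cases} \tag{2.4}$$
where $c\neq0$ is a constant.

We regard the $\Psi_a(j)$ as variables, identifying $\Psi_a(j)$ with $\Psi_a(j-1)$ when $i_j\ne a$. The *window* $j$ is the set of the $\Psi_a(l)$ with $j-\ell\le l\le j$. It has $\ell+\operatorname{rank}\mathsf G$ elements.

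The variable $\Psi_a(j)$ has *degree* $\omega_a$ and *class* $w_j\omega_a$. These are its weights under the left and right actions of the maximal torus on all $F_j$. The function $t_j$ has class $\beta_j$, and $\Delta_\gamma(j)$ has class $\gamma$.

**Lemma 2.1.** *The variables $\Psi_a(j)$ are algebraically independent. A Laurent polynomial in them involves only window $j$ if and only if it is a function of $F_j$ alone.*

*Proof.* Prescribe nonzero values of the variables $\Psi_a(r)$ for $r$ in a finite interval. Start with a torus element whose principal minors are the values at the left end. Define lower triangular elements recursively by
$$b_r=b_{r-1}\,x_a(y)\,\bar s_a\,x_a(y^{-1}),\qquad a=i_r,\quad y=\Psi_a(r)/\Psi_a(r-1).$$
The new factor corresponds to $\left(\begin{smallmatrix}y&0\\1&y^{-1}\end{smallmatrix}\right)$, so $b_r$ has the prescribed principal minors. Since $U\bar s_aU=x_a(\mathbb C)\bar s_aU$, there is a framed fused flag with $F_r\bar w_r\in b_rU$. This proves independence.

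By (2.3), the variables of window $j$ are functions of $F_j$. They are $U_-$-invariant, and their number is $\dim U_-\backslash\mathsf G$. A Laurent polynomial that is a function of $F_j$ is therefore algebraic over them. By independence it involves no other variables. ∎

### 2.3 Regularity

Let $a=i_j$, and let $j^-$ be the previous occurrence of $a$. Put
$$\Pi_j=\prod_{b\sim a}\Psi_b(j),\qquad Y_j=\frac{\Psi_a(j)}{\Psi_a(j-1)},\qquad A_j=Y_jY_{j^-}\frac{\Pi_{j^-}}{\Pi_j},\qquad \theta_j=Y_j(1+A_j^{-1}).$$
Then $Y_j$ has class $\beta_j$. Since $w_j\omega_a+w_{j-1}\omega_a$ is the class of $\Pi_j$, the monomial $A_j$ has class $0$.

Let $R_a$ be the algebra generated by the $\Psi_a(l)$, the $\Psi_b(l)^{\pm1}$ for $b\ne a$, and the $\theta_l$ with $i_l=a$. Put $R=\bigcap_aR_a$.

**Lemma 2.2.** *Let $0\neq f\in R$ be homogeneous for degree and class.*

(a) *If $f$ has degree $\omega_o$ and class $\gamma$ and involves only window $j$, then $\gamma\in\Omega$ and $f$ is a multiple of $\Delta_\gamma(j)$.*

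(b) *If $f$ has degree $0$ and class $\beta_j$ and involves only windows $j-1$ and $j$, then $f$ is a multiple of $t_j$.*

*Proof.* We first show that $f$ is regular. Let $a=i_j$, and let $\tilde\Psi_a(j)$ be the component of $Q_a(j)$ of weight $\omega_a-\alpha_a$, suitably normalised. The minor identity [FZ, Theorem 1.17], applied to $F_{j-1}\bar w_{j-1}$, is the QQ-relation
$$\Psi_a(j-1)\tilde\Psi_a(j)-\Psi_a(j)\tilde\Psi_a(j-1)=\Pi_j .$$
Combining the relations at $j$ and $j^-$ gives
$$\theta_j\,\Pi_{j^-}=\Psi_a(j^--1)\tilde\Psi_a(j)-\Psi_a(j)\tilde\Psi_a(j^--1).$$
So an element of $R_a$ has poles only on the divisors $\Psi_b(l)=0$ with $b\ne a$.

An irreducible component $D$ of the polar divisor of $f$ must then be a component of such divisors for two different nodes $b$. The divisor $\Psi_b(l)=0$ is stable under left multiplication by the maximal parabolic subgroup fixing the line $\mathbb Cv_b^*$, and this subgroup is connected. Hence $D$ is stable under two different maximal parabolic subgroups containing $U_-$, and so under $\mathsf G$. This is impossible, because $Q_b(l)\ne0$ and $V(\omega_b)$ is irreducible.

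In case (a), $f$ is a regular function of $F_j$ which transforms like $\Psi_o$ under the lower Borel subgroup. Such functions have the form $\langle v_o^*,F_je\rangle$ with $e\in V(\omega_o)$, and the class determines the weight of $e$.

In case (b), $f$ is a regular function of $F_j$ and $t_j$ which is invariant under the lower Borel subgroup. So it is a polynomial in $t_j$, and its class makes it linear. ∎

## 3 Yangian modules as vector bundles

### 3.1 Facts about Yangians

Let $\mathcal Y$ be the Yangian of $\mathfrak g$, with Drinfeld generators $x^\pm_{a,n},\xi_{a,n}$ and series $x_a^\pm(u),\xi_a(u)$, in the conventions of [HZ]. Let $\mathcal Y'$ be the subalgebra generated by all these generators except $x^-_{o,0}$. It is the shifted Yangian for the fundamental coweight of $o$, and it contains $U(\mathfrak p)$. We use the following known facts.

**(Y1) Structure** ([FKPRW], [HZ, §2]). The coproduct maps $\mathcal Y'$ into $\mathcal Y\otimes\mathcal Y'$. For the loop filtration, $\operatorname{gr}\mathcal Y=U(\mathfrak g[t])$ as a Hopf algebra. Since $o$ is cominuscule, the PBW theorem gives $\operatorname{gr}\mathcal Y'=U(\mathfrak p+t\mathfrak g[t])$. The coproduct satisfies
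$$x_b^+(u)\mapsto x_b^+(u)\otimes1+\xi_b(u)\otimes x_b^+(u)+\cdots,\qquad \xi_b(u)\mapsto\xi_b(u)\otimes\xi_b(u)+\cdots,$$
where the omitted terms strictly lower the weight of the first factor.

**(Y2) $q$-characters** ([HZ, §3]). The *monomials* of a finite-dimensional module are the joint generalised eigenvalues of the $\xi_a(u)$. For $\mathcal Y'$-modules we first multiply $\xi_o(u)$ by $u$. They are Laurent monomials in the symbols $\Psi_{a,k}$, $k\in\mathbb C$, where $\Psi_{a,k}$ stands for $u+k/2$ at node $a$. The $q$-character $\chi_q$ is their sum with multiplicities. It is additive, multiplicative, and injective on Grothendieck groups. Put
$$Y_{a,k}=\frac{\Psi_{a,k+d_a}}{\Psi_{a,k-d_a}},\qquad A_{a,k}=\prod_b\frac{\Psi_{b,k+c_{ab}}}{\Psi_{b,k-c_{ab}}}.$$
The finite-dimensional simple modules $L(m)$ are determined by their highest monomials $m$. For $\mathcal Y$ these are the products of $Y_{a,k}$'s. For $\mathcal Y'$ they are such products multiplied by one $\Psi_{o,k}$. The module $L(\Psi_{o,2ds})$ is one-dimensional, of weight $s$ times the fundamental weight of $o$.

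**(Y3) Poles.** By the defining relation between $\xi_b$ and $x_a^\pm$, the polar part of $x_a^\pm(u)$ at $u=-k/2$ maps the generalised eigenspace of $m$ to that of $mA_{a,k}^{\pm1}$.

**(Y4) Rank one** ([BK], [HZ, §6]). A finite-dimensional simple module over a shifted Yangian of $\mathfrak{sl}_2$ is a tensor product of one-dimensional modules and Kirillov–Reshetikhin modules.

We identify the variables of Section 2 with some of the $\Psi_{a,k}$ by
$$\Psi_a(j-1)=\Psi_{a,k_j-d_a},\qquad\Psi_a(j)=\Psi_{a,k_j+d_a}\qquad(a=i_j),$$
reading $n'$ as $n$ on the right-hand sides. We call these the *lattice variables*. Then $Y_j=Y_{a,k_j}$ and $A_j=A_{a,k_j-d_a}$. Every other $A_{a,k}$ contains no lattice variable.

Give class $0$ to all other variables. Then every $A_{a,k}$ has class $0$. By (Y3), each finite-dimensional module is the direct sum of submodules whose monomials have a fixed class.

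**(Y5) Fundamental modules** ([FrM, §6], transferred to Yangians by [GT]). The module $W_j=L(Y_j)$ has lowest monomial $Y_l^{-1}$ with $k_l=k_j-\kappa$. Its monomials other than the highest and the lowest involve only $Y_r$ with $k_j-\kappa<k_r<k_j$.

Comparing classes gives $l=j-\ell$. So $\chi_q(W_j)$ involves only $Y_{j-\ell},\dots,Y_j$.

**From modules to bundles.** Let $\mathcal C$ be the category of finite-dimensional $\mathcal Y'$-modules on which the Cartan subalgebra acts semisimply with integral weights. Each $E\in\mathcal C$ is a $P$-module. We write $E$ also for the bundle $G\times_PE$. Thus $L(\Psi_{o,2ds})=\mathcal O(-s)$. If $M$ is a finite-dimensional $\mathcal Y$-module, then $M\otimes E\in\mathcal C$, and as a bundle it is a sum of copies of $E$.

Both Yangians have a shift automorphism, which gives a functor $\tau$ replacing each $\Psi_{a,k}$ by $\Psi_{a,k+2d}$. Checking on $U(\mathfrak p)$, $\xi_{a,1}$ and $x^-_{o,1}$ shows that $\tau(M\otimes E)=\tau M\otimes\tau E$.

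### 3.2 Three preparatory statements

**Lemma 3.1.** *If a finite-dimensional $\mathcal Y$- or $\mathcal Y'$-module has only lattice variables in its $q$-character, then its $q$-character lies in $R$. In particular, $\chi_q(W_j)$ is a nonzero multiple of $t_j$.*

*Proof.* We follow [FrM]. Restrict to the subalgebra generated by $x_a^\pm(u)$ and all $\xi_b(u)$. A simple subquotient is spanned by $x_a^-$-monomials applied to any singular eigenvector, so it stays simple over the rank-one algebra.

By (Y3) and (Y4), its $q$-character is a product of three kinds of factors: a Laurent monomial in the variables of the other nodes, some $\Psi_{a,k}$, and Kirillov–Reshetikhin characters written with the full monomials $A_{a,k}$. A Kirillov–Reshetikhin character $\chi_s$ of length $s$ with last variable $Y_j$ satisfies
$$\chi_s=\theta_j\chi_{s-1}-(\Pi_j/\Pi_{j^-})\chi_{s-2}.$$
So all factors lie in $R_a$. In type $C_n$, the factors belonging to $n'$ also lie in $R_n$, and conversely, since these two nodes are not adjacent.

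The last claim follows from (Y5) and Lemma 2.2(b). ∎

Let $M^*$ be the dual of $M$ with evaluation $M^*\otimes M\to\mathbb C$ and coevaluation $\mathbb C\to M\otimes M^*$. Let ${}^*M$ be the dual on the other side.

**Lemma 3.2.** $W_j^*\cong W_{j+\ell}$.

*Proof.* The dual of a fundamental module is fundamental. The series $\xi_b(u)$ act as $1$ on the coevaluation vector. Take its component along the highest vector of $W_j$. By (Y1), the lowest monomial of $W_j^*$ is $Y_j^{-1}$. Now apply (Y5). ∎

Say that a monomial or a module is *bounded by $j$* if it involves only the variables $\Psi_a(r)$ with $r\le j$.

**Lemma 3.3.** *Let $E=L(m)\in\mathcal C$, where $m$ has degree $\omega_o$ and is bounded by $j$. Then $E$ is bounded by $j$, and $L(Y_jm)$ is a submodule of $W_j\otimes E$.*

*Proof.* Write $m=\Psi_{o,k}\prod Y_{a,l}$. In each progression $\Psi_{a,k+2d_a\mathbb Z}$, the rightmost variable occurring in these factors is in a numerator and cannot cancel. So every factor is a lattice monomial bounded by $j$. The module $E$ is a subquotient of the corresponding tensor product, and (Y5) gives the first claim.

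For the second claim, it suffices to show that a weight vector $s\in W_j\otimes E$ killed by all $x_b^+(u)$ has the top weight. Then the top vector generates a simple submodule.

Consider the component of $s$ whose first factor has maximal weight. By (Y1), that first factor is singular. Hence $s=w\otimes e+\cdots$, where $w$ is the highest vector of $W_j$, $e\neq0$, and the other terms have lower first factor.

Now take the $w$-component of $x_b^+(u)s=0$. Put $a=i_j$. For $b\neq a$ we get $x_b^+(u)e=0$. For $b=a$ we get
$$\frac{u-z+d_a}{u-z}\,x_a^+(u)e=\frac{e'}{u-z},\qquad z=-\tfrac12(k_j-d_a),$$
for some vector $e'$. If $e'\neq0$, then $x_a^+(u)$ has a pole at $-\frac12(k_j+d_a)$ on $E$. By (Y3), two monomials of $E$ then differ by $A_{a,k_j+d_a}$. This involves $\Psi_{a,k_j+3d_a}$, which contradicts the bound. So $e$ is singular, and it is the highest vector of $E$. ∎

### 3.3 The modules of a window

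Let $\mathcal C_j\subset\mathcal C$ consist of the modules whose monomials have degree $\omega_o$ and involve only window $j$.

**Theorem 3.4.** *The category $\mathcal C_j$ has exactly one simple object $E_\gamma(j)$ of each class $\gamma\in\Omega$, and no others. Its $q$-character is a multiple of $\Delta_\gamma(j)$. If $(\gamma,\beta_j)\le0$, then $E_\gamma(j)=E_\gamma(j-1)$. If $(\gamma,\beta_j)=1$, there is an exact sequence*
$$0\to E_\gamma(j)\to W_j\otimes E_{\gamma-\beta_j}(j)\to E_\gamma(j-1)\to0. \tag{3.1}$$

*Proof.* By Lemmas 3.1 and 2.2(a), a simple object of $\mathcal C_j$ has a class $\gamma\in\Omega$, and its $q$-character is proportional to $\Delta_\gamma(j)$. So there is at most one for each $\gamma$. Let $S_j\subseteq\Omega$ be the set of classes that occur. It is nonempty, because $L(\Psi_o(j))\in\mathcal C_j$.

Let $\gamma\in S_j$ and $L=E_\gamma(j)=L(m)$. If $(\gamma,\beta_j)\le0$, then $L\in\mathcal C_{j-1}$ by (2.4) and Lemma 2.1.

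Suppose that $(\gamma,\beta_j)=1$. By (2.4), $\chi_q(L)$ is not a function of $F_{j-1}$, so it involves the new variable $\Psi_{i_j}(j)$. By Lemma 3.3, so does $m$. In the factorisation of $m$, this variable comes from a factor $Y_j$ or from the factor $\Psi_o(j)=Y_j\Psi_o(j-1)$. Hence $m=Y_jm_1$, where $E=L(m_1)$ is finite-dimensional and bounded by $j$.

Lemma 3.3 gives $L\subset W_j\otimes E$. By adjunction, $E$ is a quotient of $W_j^*\otimes L=W_{j+\ell}\otimes L$. This module involves only variables $\Psi_a(r)$ with $r\ge j-\ell$. Therefore $E\in\mathcal C_j$, and $E=E_{\gamma-\beta_j}(j)$.

By Lemma 3.1 and (2.4),
$$\chi_q(W_j\otimes E)=c'\bigl(\Delta_\gamma(j)-\Delta_\gamma(j-1)\bigr),\qquad c'\ne0 .$$
In particular $\Delta_\gamma(j-1)$ is a Laurent polynomial. By Lemma 2.1 it involves only window $j-1$, so it does not contain $m$. The monomial $m$ has coefficient $1$ in both $\chi_q(W_j\otimes E)$ and $\chi_q(L)$. Hence $c'\Delta_\gamma(j)=\chi_q(L)$.

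The quotient $(W_j\otimes E)/L$ is thus a nonzero object of $\mathcal C_{j-1}$ of class $\gamma$. All its composition factors are $E_\gamma(j-1)$. The lowest monomial of $W_j\otimes E$ has multiplicity one. Through its factor $Y_{j-\ell}^{-1}$ it involves a variable outside window $j$, so it belongs to the quotient. The quotient is therefore simple, which gives (3.1).

We have shown that $S_j\subseteq S_{j-1}$. The functor $\tau$ identifies $\mathcal C_{sp}$ with $\mathcal C_{(s+1)p}$, so all $S_j$ are equal to one set $S$. We have also shown that $\gamma\in S$ and $(\gamma,\beta_j)=1$ imply $\gamma-\beta_j\in S$. Every root is some $\beta_j$. So $S$ is stable under the Weyl group, and $S=\Omega$. ∎

### 3.4 Example of $\mathrm{Gr}(2,4)$

Here $o=2$. Let $\mathcal U$ and $\mathcal Q$ be the tautological bundles, and let the $j$-th letter be the node $1$ at time $2$, placed before the node $3$. The product $\chi_q(W_j)\Psi_{2,0}$ splits as
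$$\bigl(Y_{1,2}\Psi_{2,0}+Y_{1,0}^{-1}\Psi_{2,2}\bigr)+\bigl(Y_{3,0}\Psi_{2,-2}+Y_{3,-2}^{-1}\Psi_{2,0}\bigr).$$
The two sequences (3.1) at this step are
$$0\to\mathcal U\to\mathbb C^4\otimes\mathcal O\to\mathcal Q\to0,\qquad 0\to\mathfrak{sl}(\mathcal U)\to\mathbb C^4\otimes\mathcal U^*\to\Omega_{\mathbb P^5}(2)|_X\to0 .$$
Sorted into the five ranks of $\Omega$, the bundles are as follows.

| window | rank 0 | rank 1 | rank 2 | rank 3 | rank 4 |
|---|---|---|---|---|---|
| $j-1$ | $\mathcal O(-1)$ | $\mathcal O$ | $\mathcal Q,\ \mathcal U^*$ | $\Omega_{\mathbb P^5}(2)\vert_X$ | $\mathcal O(1)$ |
| $j$ | $\mathcal O(-1)$ | $\mathcal U$ | $\mathcal O,\ \mathfrak{sl}(\mathcal U)$ | $\mathcal U^*$ | $\mathcal O(1)$ |

The second row is a twist of Kapranov's collection.

## 4 Exceptional collections

### 4.1 Yangian action on Ext groups

**Lemma 4.1.** *For $E,E'\in\mathcal C$, the $\mathfrak g$-action on $\mathrm{Hom}_X(E,E')$ extends to a natural $\mathcal Y$-action. For every finite-dimensional $\mathcal Y$-module $M$,*
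$$\mathrm{Hom}_{\mathcal Y}\bigl(M,\mathrm{Hom}_X(E,E')\bigr)=\mathrm{Hom}_{\mathcal Y'}(M\otimes E,E'). \tag{4.1}$$

*Proof.* Let $\mathcal Y'$ act on $\mathcal Y\otimes E$ through the coproduct. We claim that the action map
$$\mathcal Y'\otimes_{U(\mathfrak p)}\bigl(U(\mathfrak g)\otimes E\bigr)\to\mathcal Y\otimes E$$
is bijective. Use the loop filtration, with $E$ in degree $0$, and put $\mathfrak q=\mathfrak p+t\mathfrak g[t]$. The associated graded map is induced by
$$U(\mathfrak q)\otimes_{U(\mathfrak p)}\bigl(U(\mathfrak g)\otimes E\bigr)\to U(\mathfrak g[t])\otimes E,$$
where $\mathfrak q$ acts on $E$ by evaluation at $t=0$. Since $\mathfrak q+\mathfrak g=\mathfrak g[t]$ and $\mathfrak q\cap\mathfrak g=\mathfrak p$, this map is bijective by the PBW theorem and the tensor identity.

It follows that
$$H:=\mathrm{Hom}_{\mathcal Y'}(\mathcal Y\otimes E,E')=\mathrm{Hom}_{\mathfrak p}\bigl(U(\mathfrak g),\mathrm{Hom}_{\mathbb C}(E,E')\bigr).$$
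The space of $\mathfrak g$-finite vectors on the right is $\mathrm{Hom}_X(E,E')$. Right multiplication makes $H$ a $\mathcal Y$-module. The $\mathfrak g$-finite vectors form a submodule, because $\mathfrak g$ acts locally finitely on $\mathcal Y$ by commutators. Finally, $M\otimes E=(\mathcal Y\otimes E)\otimes_{\mathcal Y}M$, which gives (4.1). ∎

**Lemma 4.2.** *For $E,E'\in\mathcal C$, the groups $\mathrm{Ext}^i_X(E,E')$ are $\mathcal Y$-modules, compatibly with the long exact sequences in both arguments. Moreover:*

(a) $\mathrm{Ext}^i_X(E,M\otimes E')=M\otimes\mathrm{Ext}^i_X(E,E')$ *and* $\mathrm{Ext}^i_X(M\otimes E,E')=\mathrm{Ext}^i_X(E,E')\otimes M^*$;

(b) $\mathrm{Ext}^i_X(\tau E,\tau E')=\tau\,\mathrm{Ext}^i_X(E,E')$;

(c) *if $E$ and $E'$ have classes $\gamma$ and $\delta$, then $\mathrm{Ext}^i_X(E,E')$ has class $\delta-\gamma$.*

*Proof.* For $i=0$, parts (a) and (b) follow from (4.1) and adjunction. For (c), let $M$ be a summand of $\mathrm{Hom}_X(E,E')$ of another class. The corresponding map $M\otimes E\to E'$ vanishes, so $M=0$.

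Let $\hat{\mathcal C}$ be the category of unions of objects of $\mathcal C$. It has enough injectives, and Lemma 4.1 extends to $E'\in\hat{\mathcal C}$ by taking limits. We claim that $\mathrm{Ext}^{>0}_X(E,I)=0$ for every injective $I$.

Let $E'\subset I$ be finite-dimensional. For large $s$, the dual of the bundle $E'$ twisted by $\mathcal O(s)$ is globally generated, and $\mathrm{Ext}_X^{>0}(E,\mathcal O(s))=0$. Put $M=\mathrm{Hom}_X(E',\mathcal O(s))$. The evaluation $M\otimes E'\to\mathcal O(s)$ is a $\mathcal Y'$-map. Its adjoint $E'\to{}^*M\otimes\mathcal O(s)$ is injective by global generation. The inclusion $E'\subset I$ extends over this embedding, so it induces zero on $\mathrm{Ext}^{>0}_X(E,-)$. Taking the limit over $E'$ proves the claim.

Thus injective resolutions in $\hat{\mathcal C}$ compute $\mathrm{Ext}_X^i(E,-)$, and $\mathrm{Hom}_X(-,I)$ is exact. This gives the action and both long exact sequences. The functor $M\otimes-$ preserves injectives, since it has an exact left adjoint. The functor $\tau$ and the decomposition by classes also preserve them. So (a), (b) and (c) pass to all $i$. ∎

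### 4.2 Bound on spectral parameters

**Theorem 4.3.** *Put $j_-=\min(j',j+\ell)$ and $j_+=\max(j',j+\ell)$. The highest monomial of every composition factor of $\mathrm{Ext}^\bullet_X(E_\gamma(j),E_\delta(j'))$ is a product of variables $Y_l$ with $j_-<l\le j_+$. In particular,*
$$\mathrm{Ext}^\bullet_X\bigl(E_\gamma(j),E_\delta(j')\bigr)\neq0\quad\Longrightarrow\quad\delta-\gamma\in\sum_{j_-<l\le j_+}\mathbb Z_{\ge0}\,\beta_l . \tag{4.2}$$

*Proof.* Let $\Sigma(j,j')$ be the set of all $Y_{a,k}$ that occur in the $q$-characters of these Ext groups, as $\gamma$ and $\delta$ range over $\Omega$. It is a finite set.

Apply Lemma 4.2(a) to (3.1), recalling that $E_{\gamma-\beta_l}(l)=E_{\gamma-\beta_l}(l-1)$. A move of the second index between $l-1$ and $l$, in either direction, can add to $\Sigma$ only variables of $W_l$. These lie among $Y_{l-\ell},\dots,Y_l$. By Lemma 3.2, the same move of the first index can add only variables of $W_{l+\ell}$. Hence
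$$\Sigma(j,j')\subseteq\Sigma(sp,sp)\cup\{Y_r: r\le j_+\}\qquad\text{if } sp\le j,j',$$
$$\Sigma(j,j')\subseteq\Sigma(sp,sp)\cup\{Y_r: r>j_--\ell\}\qquad\text{if } sp\ge j,j'.$$
By Lemma 4.2(b), $\Sigma(sp,sp)$ is the translate of $\Sigma(0,0)$ by $2ds$. For large $|s|$ it is disjoint from $\Sigma(j,j')$. So $\Sigma(j,j')$ consists of variables $Y_r$ with $j_--\ell<r\le j_+$.

A simple module with highest monomial $\prod Y_l$ has lowest monomial $\prod Y_{l-\ell}^{-1}$. Indeed, it contains the highest weight of $\bigotimes W_l$, hence also the lowest weight, and both have multiplicity one. Therefore $l\le j_+$ and $l-\ell>j_--\ell$ for each factor. Now (4.2) follows from Lemma 4.2(c). ∎

### 4.3 Proof of Theorem 1.1

Put $E_\gamma=E_\gamma(0)$.

**Semiorthogonality.** By (2.1), the roots $\beta_1,\dots,\beta_\ell$ are the negative roots. So (4.2) gives
$$\mathrm{Ext}^\bullet_X(E_\gamma,E_\delta)=0\qquad\text{unless }\delta\le\gamma. \tag{4.3}$$

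**Exceptionality.** The module $\mathrm{End}_X(E_\gamma)$ has class $0$. By Theorem 4.3, its composition factors are trivial. Then $\mathfrak g$ acts trivially on it. So the $x^\pm_{a,n}$, which have nonzero weight, act by zero, and so do the $\xi_{a,n}$. By (4.1) and Schur's lemma,
$$\mathrm{End}_X(E_\gamma)=\mathrm{End}_{\mathcal Y'}(E_\gamma)=\mathbb C .$$

Let $1\le r\le2\ell$ and $(\gamma,\beta_r)=1$. We claim that $\mathrm{Ext}^\bullet_X(E_\gamma,E_{\gamma-\beta_r}(r))=0$. Otherwise (4.2) writes $-\beta_r$ as a nonnegative combination of $\beta_{r+1},\dots,\beta_\ell$ if $r\le\ell$, or of $\beta_{\ell+1},\dots,\beta_r$ if $r>\ell$. Both are impossible, because any $\ell$ consecutive roots $\beta_l$ form a positive system.

Hence (3.1) gives
$$\mathrm{Ext}^i_X(E_\gamma,E_\gamma(r-1))\cong\mathrm{Ext}_X^{i+1}(E_\gamma,E_\gamma(r)).$$
There are exactly $N$ such values of $r$, and the other steps do not change the bundle. Therefore
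$$\mathrm{Ext}^i_X(E_\gamma,E_\gamma)\cong\mathrm{Ext}^{i+N}_X(E_\gamma,E_\gamma(2\ell)).$$
The right side vanishes for $i>0$, since $\dim X=N$.

**Fullness.** By (3.1), the triangulated subcategory of $D^b(X)$ generated by $\{E_\gamma(j)\}_{\gamma\in\Omega}$ does not depend on $j$. So it contains all the bundles $L(\Psi_o(j))$, that is, all $\mathcal O(s)$. Its right orthogonal is therefore zero. It is admissible, being generated by an exceptional collection, so it equals $D^b(X)$.

**Strongness.** We use the helix argument of Bondal and Polishchuk [BP], in the block form of [BS], and include it for completeness.

For $0\le b\le N$, let $\mathbb E_b$ be the set of the $E_\gamma$ with $\omega_o-\gamma$ of height $b$. By (4.3), the members of a block $\mathbb E_b$ are mutually orthogonal, and $(\mathbb E_0,\dots,\mathbb E_N)$ is a full exceptional collection. Extend it by $\mathbb E_{b+N+1}=\mathbb E_b\otimes K_X^{-1}$. By Serre duality, any $N+1$ consecutive blocks form a full exceptional collection.

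Take $\mathcal F_0\in\mathbb E_b$ and define its successive mutations by the triangles
$$\mathcal F_k\to\bigoplus_{E\in\mathbb E_{b-k}}M_E\otimes E\to\mathcal F_{k-1},\qquad M_E=\mathrm{RHom}(E,\mathcal F_{k-1})=\mathrm{RHom}(\mathcal F_k,E)^*.$$
Mutation through the whole collection is the Serre functor [Bo], so $\mathcal F_N=\mathcal F_0\otimes K_X$.

Induction on $k$, using the first formula for $M_E$, shows that all $M_E$ and $\mathcal F_k$ lie in degrees $\ge0$. Descending induction from $k=N$, using the second formula, shows that they lie in degrees $\le0$. Hence $\mathcal F_0$ has a finite left resolution by sums of members of $\mathbb E_{b-1},\dots,\mathbb E_{b-N-1}$.

Fix $E\in\mathbb E_a$. The groups $\mathrm{Ext}^{>0}(E,-)$ vanish on $\mathbb E_b$ for $a-N\le b\le a$. The resolutions and induction on $b$ give
$$\mathrm{Ext}_X^{>0}(\mathbb E_a,\mathbb E_b)=0\qquad\text{for all } b\ge a-N. \tag{4.4}$$

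**Morphisms.** Fix $\gamma$ and consider the Euler characteristic
$$\lambda(E')=\sum_i(-1)^i\chi_q\bigl(\mathrm{Ext}^i_X(E_\gamma,E')\bigr).$$
By (Y2), Lemma 3.1 and Lemma 4.2(a), it defines a $\mathbb C[t_l]$-linear functional on the span of the $\Delta_\delta(j)$ over $\mathbb C[t_l:l\in\mathbb Z]$.

For $j=0$ and $j'=\ell$ the interval in (4.2) is empty. So $\lambda(\Delta_\eta(\ell))=0$ for $\eta\ne\gamma$. Expanding $\Delta_\delta(0)$ in the $\Delta_\eta(\ell)$ gives
$$\lambda(\Delta_\delta(0))=\lambda(\Delta_\gamma(\ell))\,\langle e_\gamma^*,F_\ell^{-1}F_0\,e_\delta\rangle .$$
The case $\delta=\gamma$ shows that $\lambda(\Delta_\gamma(\ell))$ is a nonzero constant. Together with (4.4), this yields
$$\chi_q\bigl(\mathrm{Hom}_X(E_\gamma,E_\delta)\bigr)=c_{\gamma\delta}\,\langle e_\gamma^*,F_\ell^{-1}F_0\,e_\delta\rangle,\qquad c_{\gamma\delta}\in\mathbb C^\times. \tag{4.5}$$
This extends the bilinear formula for transfer matrices in [ESV], which pairs two extremal Q-vectors.

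The element $F_0^{-1}F_\ell=u_1(t_1)\cdots u_\ell(t_\ell)$ runs through all of $U$. So the right side of (4.5) is nonzero exactly when $e_\gamma$ occurs in $U\cdot e_\delta$. In a minuscule representation this means $\delta\le\gamma$. Identifying $\Omega$ with the poset of Schubert varieties proves the theorem in types $A,D,E,C$.

**Remaining cases.** The only other irreducible spaces are the odd-dimensional quadrics. Their Schubert varieties form a chain. Kapranov's collection $(\mathcal S,\mathcal O,\dots,\mathcal O(N-1))$, with $\mathcal S$ the spinor subbundle, is full and strong [Ka]. It has nonzero morphisms from each member to every later one.

For a product of irreducible spaces, take exterior tensor products of the bundles. The Bruhat order is the product order, and the Künneth formula finishes the proof. ∎

## 5 Applications

**Corollary 5.1.** *Let $X$ be irreducible and not an odd-dimensional quadric. The pullback of $\bigoplus_\gamma E_\gamma$ to the total space of $K_X$ is a tilting bundle.*

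*Proof.* The projection to $X$ is affine, so the pullback generates. Its self-extensions are the groups $\mathrm{Ext}^i_X(E_\gamma,E_\delta\otimes K_X^{-s})$ with $s\ge0$. They vanish for $i>0$ by (4.4). ∎

**Corollary 5.2.** *If $G$ has no simple factor of type $F_4$ or $E_8$, then $G/B$ has a full strong exceptional collection of equivariant vector bundles. In particular this holds for $E_6$ and $E_7$.*

*Proof.* We use induction on the rank and the fibration argument of [Sa], [CDM]. We may assume that $G$ is simple. There is a fibration $\pi:G/B\to X$ onto a Hermitian symmetric space, with $X=Q^5$ for $G_2$. Its fibre is the flag variety of a Levi subgroup $L$ with no factor $F_4$ or $E_8$.

Let $\mathcal F_1,\dots,\mathcal F_r$ be the collection on the fibre. The centre of $[L,L]$ acts on each $\mathcal F_i$ by a character. Extending this character to the centre of $L$ makes $\mathcal F_i$ equivariant under $P$. So $\mathcal F_i$ extends to a $G$-equivariant bundle on $G/B$.

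The complex $R\pi_*\mathcal Hom(\mathcal F_i,\mathcal F_{i'})$ is zero for $i>i'$, is $\mathcal O_X$ for $i=i'$, and is a vector bundle for $i<i'$. Hence the bundles $\mathcal F_i\otimes\pi^*(E_Z\otimes\mathcal O(n_i))$ form an exceptional collection, which is full by [Sa, Theorem 3.1]. For $n_1\ll\dots\ll n_r$ it is strong by Serre vanishing. ∎

## 6 Conclusions and outlook

On a Hermitian symmetric space, a fused flag encodes an exceptional collection. Its coordinates in a window give the bundles, its elementary steps give the mutations, and the transition matrix across one window gives the morphisms.

The essential use of the cominuscule hypothesis is in Lemma 4.1, where induction from $\mathcal Y'$ to $\mathcal Y$ coincides with induction from $\mathfrak p$ to $\mathfrak g$. For other nodes, the shifted Yangian omits further generators. Induction then describes an orbit in the affine Grassmannian, which is an affine bundle over $G/P$. For adjoint varieties the fibres are lines, so this is the natural next case. A full strong collection of equivariant bundles on the adjoint varieties of $F_4$ and $E_8$ would remove the restriction in Corollary 5.2.
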